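\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\kk}{\Bbbk}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Entropy and Minkowski's bound for number fields of odd degree}
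\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge5$ be odd and let $\delta>0$. We prove that all but $O(D^\epsilon)$ of the number fields of degree $n$ with $|\mathrm{disc}|\le D$ have, in every ideal class, an integral ideal of norm less than $\delta\sqrt{|\mathrm{disc}|}$. For totally real fields this is a theorem of Einsiedler, Lindenstrauss, Michel and Venkatesh; here the signature is arbitrary. The statement is false in every even degree. The proof uses the dynamics of a non-maximal diagonal group on the space of lattices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the main results}
Let $K$ be a number field of degree $n$, and let $D_K$ be the absolute value of its discriminant. For an ideal class $\fc$ of $K$, let $m(\fc)$ be the least norm of an integral ideal in $\fc$. By Minkowski's theorem,
\[
 m(\fc)\ll_n\sqrt{D_K}.
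\]
For quadratic fields this order of magnitude is attained. An example is the class of the prime above $p$ in $\QQ(\sqrt{-pq})$, where $p<q<2p$ are primes.

M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh \cite{ELMV} conjectured that $m(\fc)=o(\sqrt{D_K})$ for totally real fields of fixed degree $n\ge3$, and proved that exceptions are very rare. We show that in odd degree $n\ge5$ their theorem needs no assumption on the signature. Let $R_K$ be the regulator of $K$, and put
\[
 h_\delta(K)=\#\bigl\{\fc:\ m(\fc)\ge\delta\sqrt{D_K}\bigr\}.
\]

\begin{theorem}\label{main}
Let $n\ge5$ be odd. For all $\delta,\epsilon>0$,
\[
 \sum_{[K:\QQ]=n,\ D_K\le D}R_K\,h_\delta(K)\ \ll_{n,\delta,\epsilon}\ D^\epsilon,
\]
where $K$ runs over isomorphism classes of fields of all signatures.
\end{theorem}

Since $R_K\gg_n1$, we obtain the following at once.

\begin{corollary}
Let $n\ge5$ be odd.
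\begin{enumerate}
\item[(a)] For fixed $\delta,\epsilon>0$, only $O(D^\epsilon)$ fields of degree $n$ with $D_K\le D$ have a class with $m(\fc)\ge\delta\sqrt{D_K}$.
\item[(b)] For fixed $\rho>0$, one has $\max_\fc m(\fc)=o(\sqrt{D_K})$ as $K$ runs over all fields of degree $n$ with $R_K\ge D_K^\rho$.
\end{enumerate}
\end{corollary}

For comparison, there are already $\gg D^{1/(n-1)}/\log D$ fields $\QQ(p^{1/n})$ with $D_K\le D$. The parity assumption cannot be dropped.

\begin{proposition}\label{even}
For every even $n$ there is $\delta>0$ such that, for large $D$, there are $\gg D^{1/n}/\log D$ fields of degree $n$ with $D_K\le D$ and $h_\delta(K)>0$.
\end{proposition}

\subsection{Connection to the totally real case}
Fix a signature $(r_1,r_2)$ and write
\[
 V=\RR^{r_1}\times\CC^{r_2}=V_1\oplus\dots\oplus V_r,\qquad d_j=\dim_\RR V_j,\qquad r=r_1+r_2 .
\]
Let $G=\SL(V)\cong\SL(n,\RR)$, and let $X$ be the space of lattices of covolume one in $V$. Let $A<G$ consist of the elements acting by a positive scalar on each $V_j$. The argument of \cite{ELMV} has three parts.
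\begin{enumerate}
\item[(i)] The classes counted by $h_\delta$ give well separated $A$-orbits in one compact set.
\item[(ii)] An $A$-invariant measure with compact support has zero entropy.
\item[(iii)] Hence a compact invariant set has room for only few separated orbits.
\end{enumerate}
When $r_2=0$, the group $A$ is the full positive diagonal group, and (ii) comes from the measure classification of Einsiedler, Katok and Lindenstrauss \cite{EKL}. When $r_2>0$, the torus $A$ is not maximal and its centralizer contains $\SL(2,\RR)^{r_2}$. Later classification theorems treat maximal split tori \cite{EL2}, or non-maximal tori in forms of $\SL_2^k$ \cite{EL3}, and do not cover this action. To our knowledge, the estimate of Theorem \ref{main} has not appeared for any signature with $r_2>0$. Most of the paper is a direct proof of (ii).

\begin{theorem}\label{zero}
Let $n\ge5$ be odd and let $Y\subset X$ be compact and $A$-invariant. Then $h_\mu(a)=0$ for every $a\in A$ and every $A$-invariant ergodic probability measure $\mu$ on $Y$.
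\end{theorem}

\subsection{Outline of the argument}
Positive entropy gives a unipotent group along which $\mu$ has non-trivial leaf-wise measures. We move two nearby points along this group until they drift apart. This is the idea of Lindenstrauss' low entropy method \cite{L,EKL}, which goes back to Ratner \cite{R1}. We only need to find a unipotent orbit inside $Y$, so we work with the supports of the leaf-wise measures.

The difficulty is that the two points may drift apart at a scale where the leaf-wise measure is degenerate. We avoid this by showing that suitable pairs exist at a positive proportion of all scales. For that we bound the probability of returning very close to an orbit of the centralizer of the unipotent group. The bound combines polynomial divergence, as in the linearization technique \cite{DM}, with a count of integer matrices which almost commute with that group. Arithmetic separation is used together with entropy in a related way in \cite{BL,EL3}. The count of matrices is the main place where $n$ has to be odd.

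Part (i) is carried out in \S\ref{classes}, the matrices are counted in \S\ref{matrices}, and Theorem \ref{zero} is proved in \S\ref{rigidity}. In \S\ref{conclusion} we prove Theorem \ref{main} and Proposition \ref{even}.

Except in \S\ref{evendeg}, $n\ge5$ is odd. Thus $r\ge3$ and $V_1=\RR e_1$ is a line. We use the Euclidean norm on $V$ and the operator norm on $\End(V)$. For $y\in X$, we write $\End(y)$ for the ring of linear maps sending $y$ into itself, and $\Gamma_y$ for the stabilizer of $y$ in $G$. Implied constants may depend on $n$ and on the compact set under discussion.

\section{Dynamical description of ideal classes}\label{classes}

\subsection{Ideal lattices and Mahler's criterion}
Put $N(z)=\prod_j|z_j|^{d_j}$ for $z\in V$, and
\[
 Y_\delta=\{y\in X:\ N(z)\ge\delta\text{ for all nonzero }z\in y\}.
\]
This set is $A$-invariant and closed, and it is compact by Mahler's criterion.

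For each isomorphism class of fields $K$ of our signature, fix an identification $K\otimes\RR=V$. For each class $\fc$, fix a fractional ideal $\fa\in\fc^{-1}$. It has covolume $2^{-r_2}\sqrt{D_K}\,N\fa$ in $V$; let $y_\fc=\lambda\fa$ be its rescaling to covolume one. The integral ideals in $\fc$ are the $z\fa^{-1}$ with $0\ne z\in\fa$. Hence $m(\fc)\ge\delta\sqrt{D_K}$ implies $y_\fc\in Y_\delta$.

Taking absolute values of coordinates maps the units of $K$ onto a lattice $A_K<A$ of covolume $\asymp R_K$. Choose representatives in $A$ of a maximal $1$-separated subset of $A/A_K$; there are $\gg R_K$ of them. Let $\cP(D)$ be the family of lattices $ay_\fc\in Y_\delta$ indexed by the triples $(K,\fc,a)$, where $D_K\le D$, $m(\fc)\ge\delta\sqrt{D_K}$, and $a$ is one of these representatives. Then, summing over the fields of our signature,
\begin{equation}\label{size}
 \#\cP(D)\gg\sum_{D_K\le D}R_Kh_\delta(K).
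\end{equation}

\subsection{Separation}
Let $g^0$ denote the block diagonal part of $g$, that is, its component in $\bigoplus_j\End(V_j)$. The following is an analogue of the separation property in \cite{ELMV}.

\begin{proposition}\label{separation}
There is $\eta>0$ with the following property. If $y,y'\in\cP(D)$ come from different triples and $y'=gy$ with $\|g-1\|<\eta$, then $\|g-g^0\|\gg D^{-2n}$.
\end{proposition}

\begin{proof}
Let the triples be $(K,\fc,a)$ and $(K',\fc',a')$. View $V$ as a subalgebra of $\End(V)$. By Minkowski's second theorem, $K$ and $K'$ have $\QQ$-bases $(\omega_i)$ and $(\omega_i')$ consisting of algebraic integers of length $O(\sqrt D)$. All $\omega_i$ and all $g^{-1}\omega'_ig$ lie in $\End(y)$.

Suppose first that $g^{-1}K'g=K$. Then conjugation by $g$ is an automorphism of the algebra $V$. There are finitely many of these, so for small $\eta$ it is trivial. Thus $g\in V^\times$ and $K=K'$. The element $ga{a'}^{-1}\lambda/\lambda'$ of $V^\times$ maps $\fa$ onto $\fa'$, so it lies in $K^\times$. Hence $\fc=\fc'$, and this element is a unit. For small $\eta$ this forces $a=a'$, a contradiction.

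So some $\theta=g^{-1}\omega'_ig$ is not in $K$. Then the $2n$ elements $\omega_l$, $\omega_l\theta$ of the lattice $\End(y)$ are linearly independent. As $y$ lies in a compact set, their exterior product has norm $\gg1$. Each of them has norm $O(D)$ and lies within $O(D\|g-g^0\|)$ of $\bigoplus_j\End(V_j)$. This space has dimension $r_1+4r_2=2n-r_1<2n$. Therefore $1\ll D^{2n}\|g-g^0\|$.
\end{proof}

\section{Integer matrices almost commuting with a unipotent group}\label{matrices}

In this section and the next, $Y\subset X$ is compact and $A$-invariant.

\subsection{Rational subspaces}
A subspace is \emph{$y$-rational} if it is spanned by vectors of the lattice $y$.

\begin{lemma}\label{dio}
Let $y\in Y$ and $H\ge2$. Let $W$ be a $y$-rational subspace of dimension $0<d<n$ in which $y\cap W$ has covolume at most $H$. Then, for each $j$, some unit vector of $V_j$ is at distance at least $H^{-O(1)}$ from $W$. If $d<n/2$, this holds for every unit vector of $V_j$.
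\end{lemma}

\begin{proof}
Let $w$ be the exterior product of a basis of $y\cap W$. Then $\|aw\|\gg1$ for all $a\in A$, because $Ay\subset Y$. Write $w=\sum_{i=0}^{d_j}w_i$, where $w_i$ has $i$ factors in $V_j$ and the others in $V_j^\perp$. A suitable one-parameter subgroup of $A$ multiplies $w_i$ by $e^{t(dd_j/n-i)}$. Taking for $t$ a large multiple of $\log H$, we get
\[
 \sum_{i\le dd_j/n}\|w_i\|\ge H^{-O(1)}.
\]
Only indices $i<d_j$ occur here, so the sum is $\ll\max_v\|v\wedge w\|$, where $v$ runs over the unit vectors of $V_j$. If $d<n/2$, only $i=0$ occurs, and $\|w_0\|\le\|v\wedge w\|$ for every such $v$. Finally, $\|v\wedge w\|=\|w\|\dist(v,W)$.
\end{proof}

The dual lattices also form a compact invariant set, so the lemma holds in $V^*=\bigoplus V_j^*$ as well.

Let $\KK\supset\RR$ be a field and $\kk\subset\KK$ a subfield. Call a $\kk$-structure on $V\otimes\KK$ \emph{admissible} if, for each $j$,
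\begin{itemize}
\item no proper $\kk$-rational subspace contains $V_j\otimes\KK$, and
\item every $\kk$-rational subspace meeting $V_j\otimes\KK$ non-trivially has dimension greater than $n/2$,
\end{itemize}
and the same holds in the dual space. Since $n$ is odd, every $y\in Y$ defines an admissible $\QQ$-structure on $V$.

Fix $j\ne k$ and a nonzero subspace $\fu\subset\Hom(V_k,V_j)\subset\End(V)$. The product of any two elements of $\fu$ is zero. We call $\fu$ \emph{non-degenerate} if the images of its elements span $V_j$, or if the images of their transposes span $V_k^*$. Everything commuting with $\fu$ then preserves $V_j$, respectively $V_k^*$. If $\fu$ is \emph{degenerate}, then $\fu=\RR\,v\otimes\ell$ with unit vectors $v\in V_j$ and $\ell\in V_k^*$. In that case we put
\[
 |x|_\fu=\|xv\|+\sup\{\dist(xz,\RR v):\ z\in\ker\ell,\ \|z\|=1\}.
\]

\begin{lemma}\label{algebra}
Fix an admissible $\kk$-structure, and let $\cA$ be a unital $\kk$-algebra of $\kk$-rational endomorphisms.
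\begin{enumerate}
\item[(a)] If $\cA$ preserves one of the spaces $V_i\otimes\KK$ or $V_i^*\otimes\KK$, then $\cA$ is a field.
\item[(b)] Let $\fu$ be degenerate and let $\cA$ commute with it. If $x\in\cA\otimes_\kk\KK$ satisfies $xv=0$ and $x(\ker\ell)\subset\KK v$, then $x=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By duality assume that $\cA$ preserves $E=V_i\otimes\KK$. Let $0\ne x\in\cA$. Its kernel is a proper rational subspace, so $xE\ne0$. Thus the image of $x$ meets $E$, and $x$ has rank greater than $n/2$. It follows that $\cA$ has no zero divisors, so it is a division algebra.

Let $z$ be an additive commutator in $\cA$. It has trace zero on $E$, and $\dim E\le2$, so $z^2$ is scalar on $E$. The degree $[\kk(z):\kk]$ divides $n$ and is therefore odd, so $z\in\kk[z^2]$. Hence $z$ is scalar on $E$. Having trace zero, it vanishes on $E$, and so $z=0$.

(b) The algebra $\cA\otimes\KK$ preserves the flag $\KK v\subset\ker\ell$. An element $x$ as in (b) satisfies $(v\otimes\ell)x=x(v\otimes\ell)=0$, so $\ell x=0$. Such elements therefore form a nilpotent ideal. In characteristic zero this ideal lies in $\mathcal N\otimes\KK$, where $\mathcal N$ is the radical of $\cA$. The elements of $\mathcal N$ are nilpotent, so they kill $v$ and $\ell$.

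Suppose $x\ne0$. If $x(\ker\ell)\ne0$, let $W$ be the sum of the images of the elements of $\mathcal N$. Otherwise $\ker x=\ker\ell$, and we let $W$ be their common kernel. In both cases $W$ is rational and $v\in W\subset\ker\ell$. So $W$ and its annihilator both have dimension greater than $n/2$, which is impossible.
\end{proof}

\subsection{A quantitative version}
Write $\|[x,\fu]\|=\sup\{\|xZ-Zx\|:Z\in\fu,\ \|Z\|\le1\}$.

\begin{lemma}\label{approx}
There is $\kappa\ge2$ with the following property. Let $H\ge\kappa$ and $y\in Y$, and let $\cE$ be a set of elements $x\in\End(y)$ with $\|x\|\le H$ and $\|[x,\fu]\|\le H^{-\kappa}$.
\begin{enumerate}
\item[(a)] If $\fu$ is non-degenerate, then $\QQ[\cE]$ is a product of fields.
\item[(b)] If $\fu$ is degenerate, then $\|x\|\le H^\kappa|x|_\fu$ for all $x$ in the real span of $\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose there are counterexamples $(H_\kappa,y_\kappa,\cE_\kappa)$ for $\kappa=2,3,\dots$. We pass to a field of the kind introduced by Robinson \cite{Ro}. Fix a non-principal ultrafilter; below, statements about $\kappa$ are meant on a set in this ultrafilter. A real sequence $(t_\kappa)$ is \emph{moderate} if $|t_\kappa|\le H_\kappa^{c}$ for some $c$, and \emph{negligible} if $|t_\kappa|\le H_\kappa^{-c}$ for each $c$. Moderate sequences modulo negligible ones form a field $\KK\supset\RR$. A negligible sequence of integers is zero. Let $\kk\subset\KK$ be the subfield generated by the moderate sequences of integers.

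Bounded bases of the lattices $y_\kappa$ define a $\kk$-structure on $V\otimes\KK$. A $\kk$-rational subspace comes from $y_\kappa$-rational subspaces of the same dimension and of moderate covolume. So the structure is admissible by Lemma \ref{dio} and its dual.

Choose a maximal linearly independent subset of each $\cE_\kappa$. These subsets define $\kk$-rational endomorphisms $x_1,\dots,x_d$ which commute with $\fu$. Let $\cA$ be the algebra they generate.

In case (a), $\cA$ is a field by Lemma \ref{algebra}(a). So the $x_i$ commute, and each is annihilated by a polynomial with moderate integer coefficients and nonzero discriminant. These are identities between integer matrices, so they hold exactly at the index $\kappa$. Commuting semisimple matrices generate a product of fields, a contradiction.

In case (b), the span of $\cE_\kappa$ contains $x_\kappa$ with $\|x_\kappa\|=1$ and $|x_\kappa|_\fu<H_\kappa^{-\kappa}$. By Cramer's rule, its coordinates in the chosen basis are moderate. So $(x_\kappa)$ defines a nonzero element of $\cA\otimes\KK$, which contradicts Lemma \ref{algebra}(b).
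\end{proof}

\begin{proposition}\label{count}
For every $\theta>0$ there is a finite set $\Theta\subset(0,1/10]$ with the following property. For all large $m$ and all $y\in Y$ there is $\epsilon\in\Theta$ such that, with $H=2^{\epsilon m}$, at most $H^\theta$ elements $\gamma\in\Gamma_y$ satisfy
\begin{equation}\label{gamma}
 \|\gamma\|\le H^3,\qquad\|[\gamma,\fu]\|\le2^{-m/2},\qquad |\gamma|_\fu\le m .
\end{equation}
The last condition is imposed only if $\fu$ is degenerate.
\end{proposition}

\begin{proof}
Fix $q>1+3\kappa n^2/\theta$ and put $\epsilon_i=q^{-i}/(6\kappa)$ for $0\le i\le n^2+1$. Let $\Theta$ be the set of these numbers. Let $\cE_i$ consist of all $x\in\End(y)$ with $\|x\|\le2^{3\epsilon_im}$ and $\|[x,\fu]\|\le2^{-m/2}$. For large $m$, Lemma \ref{approx} applies to each $\cE_i$.

If $\fu$ is non-degenerate, take $\epsilon=\epsilon_0$. The elements $\gamma$ are then integral units in a product of fields of total degree at most $n$. Their logarithmic embeddings lie in a cube of side $O(\log H)$. A unit cube contains the embeddings of only $O_n(1)$ units, since there are finitely many algebraic integers of bounded degree with bounded conjugates. So there are $O((\log H)^n)$ elements $\gamma$.

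If $\fu$ is degenerate, choose $i$ such that $\cE_i$ and $\cE_{i+1}$ have the same span, and take $\epsilon=\epsilon_i$. Lemma \ref{approx}(b), applied to $\cE_{i+1}$, gives $\|\gamma\|\le mH^{3\kappa/q}$. There are $O\bigl((mH^{3\kappa/q})^{n^2}\bigr)$ such elements, which is less than $H^\theta$ for large $m$.
\end{proof}

\section{Invariant measures with compact support}\label{rigidity}

In this section we prove Theorem \ref{zero}. Suppose that $\mu$ is an $A$-invariant ergodic probability measure on $Y$, and that $h_\mu(a)>0$ for some $a\in A$.

\subsection{Leaf-wise measures}
We use the following standard facts; see \cite[\S\S6--9]{EL1}, or the summary in \cite[\S2]{EL3}. The coarse Lyapunov subgroups of $A$ are the groups
\[
 U=\{u_Z=1+Z:\ Z\in\Hom(V_k,V_j)\},\qquad j\ne k.
\]
Entropy is the sum of their contributions. So for one of them, fixed from now on, the leaf-wise measures $\mu_y$ are almost surely not supported on a point. We regard $\mu_y$ as a Radon measure on $\Hom(V_k,V_j)$, defined up to a scalar. Its support $F_y$ contains $0$. Moreover:
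\begin{enumerate}
\item[(L1)] There is a conull set $X'\subset Y$ such that $\mu_{u_Zy}$ is proportional to the translate of $\mu_y$ by $-Z$ whenever $y,u_Zy\in X'$.
\item[(L2)] For $a\in A$, the measure $\mu_{ay}$ is almost surely proportional to the image of $\mu_y$ under the dilation $Z\mapsto aZa^{-1}$.
\item[(L3)] For a measurable partition into bounded plaques of $U$-orbits, the conditional measures of $\mu$ are normalized restrictions of the $\mu_y$. In particular, a $\mu$-null set meets almost every orbit in a $\mu_y$-null set.
\end{enumerate}
By (L2) and ergodicity, the span of $F_y$ is almost surely a fixed subspace $\fu\ne0$. Shrinking $X'$, we may assume that for all $y\in X'$ the set $F_y$ spans $\fu$ and $u_Zy\in Y$ for all $Z\in F_y$.

Let $\fu(R)$ be the open ball of radius $R$ in $\fu$. By a \emph{polynomial} we mean a real polynomial $p$ on $\fu$ of degree at most two, and we put $\|p\|_R=\sup_{\fu(R)}|p|$.

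\begin{lemma}\label{transport}
Let $B\subset Y$ be a Borel set, let $R,\lambda>0$, and put $\phi(y)=\mu_y\{Z\in\fu(R):u_Zy\in B\}$. Then, with absolute implied constants,
\begin{enumerate}
\item[(a)] $\mu\{y\in B:\ \phi(y)\le\lambda\,\mu_y(\fu(2R))\}\ll\lambda$;
\item[(b)] $\mu\{y\in Y:\ \phi(y)\ge\lambda\,\mu_y(\fu(R))\}\ll\mu(B)/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a partition into small $U$-plaques, and move it by an element of $A$ which expands $U$ strongly. Then, outside a set of arbitrarily small measure, the plaque of a point contains the ball of radius $2R$ about it. In one plaque, consider the points of $X'$ which have this property and belong to the set to be estimated. Choose a maximal $R$-separated subset of them. The $R$-balls about the chosen points cover all these points, and the $2R$-balls have bounded overlap. Sum the defining inequality over the chosen points, using (L1), and integrate over the plaques, using (L3).
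\end{proof}

\begin{lemma}\label{null}
For almost every $y$, the zero set of every nonzero polynomial is $\mu_y$-null.
\end{lemma}

\begin{proof}
Choose $b\in A$ acting on $\fu$ as multiplication by $2$. Let $J_y$ be the space of polynomials vanishing on $F_y$. By (L2) and Poincar\'e recurrence, $J_y$ is almost surely a recurrent point for the action of $b$ on a Grassmannian. This action is induced by a diagonalizable map with positive eigenvalues, so $J_y$ is fixed. Thus $J_y$ is spanned by homogeneous polynomials, and by ergodicity it is a constant space $J$. Since $F_y$ spans $\fu$, the space $J$ consists of quadratic forms. If $p\in J$, then $p(\,\cdot+Z)\in J$ for $\mu_y$-almost every $Z$, by (L1). These $Z$ lie in the kernel of the form $p$ and span $\fu$. Hence $J=0$.

Now put $\psi(y)=\sup_{p\ne0}\mu_y(\{p=0\}\cap\fu(1))/\mu_y(\fu(1))$. If the lemma fails, the Besicovitch density theorem and (L1)--(L3) show that $\psi(b^iy)\to1$ as $i\to\infty$, for $y$ in a set of positive measure. By recurrence, $\psi(b^iy)=1$ for all $i\in\ZZ$ and almost all such $y$. By compactness of the unit sphere of polynomials, for each $R$ some nonzero polynomial then vanishes on $F_y\cap\fu(R)$. This gives $J_y\ne0$, a contradiction.
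\end{proof}

Put
\[
 \omega_y(\xi,R)=\sup_{p\ne0}\frac{\mu_y\{Z\in\fu(2R):\ |p(Z)|\le\xi\|p\|_R\}}{\mu_y(\fu(R/2))}.
\]
By Lemma \ref{null} and compactness, $\omega_y(\xi,R)\to0$ almost surely as $\xi\to0$. By (L2), the distribution of $\omega_y(\xi,R)$ does not depend on $R$.

\begin{lemma}\label{decay}
There are $\delta_0>0$ and $\Omega\subset X'$ with $\mu(\Omega)>1/2$ such that the following holds. Fix $\epsilon\in(0,1)$, let $m$ be large, and put $H=2^{\epsilon m}$ and $R=2^mH$. Then for all $y\in X'$ and all nonzero polynomials $p$,
\[
 \mu_y\bigl\{Z\in\fu(R):\ u_Zy\in\Omega,\ |p(Z)|\le H^{-3/4}\|p\|_R\bigr\}\ll H^{-\delta_0}\mu_y(\fu(2R)).
\]
\end{lemma}

\begin{proof}
Let $q$ be large, and call a scale $\rho=q^i$ \emph{good} for $y$ if $\omega_y(q^{-1/2},\rho)\le1/16$. We choose $q$ so that each scale is good with probability greater than $9/10$. By the ergodic theorem, the frequency of good scales among $i\ge0$ exists almost surely. It exceeds $3/4$ on a set of measure greater than $3/5$. By Egorov's theorem, the convergence is uniform on a subset $\Omega$ of measure greater than $1/2$. Let $J_0$ be the number of scales in $[RH^{-1/4},R]$. For large $m$, at least half of these scales are good for any given point of $\Omega$.

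Fix scales $\rho_1>\dots>\rho_J$ in this range, with $J\ge J_0/2$. Let $T$ consist of those $Z$ in the set to be estimated for which all these scales are good for $u_Zy$. Let $T_i$ be the open $\rho_i/2$-neighbourhood of $T$. We claim that
\begin{equation}\label{step}
 \mu_y(T_{i+1})\le\tfrac1{16}\,\mu_y(T_i).
\end{equation}
Choose a maximal $\rho_i$-separated subset $\{Z_s\}$ of $T$. The balls $Z_s+\fu(\rho_i/2)$ are disjoint and lie in $T_i$, and the balls $Z_s+\fu(2\rho_i)$ cover $T_{i+1}$. Put $p_s=p(Z_s+\cdot\,)$. Since $\deg p\le2$,
\[
 \|p\|_R\ll(R/\rho_i)^2\|p_s\|_{\rho_i}\le H^{1/2}\|p_s\|_{\rho_i}.
\]
Every point of $T_{i+1}$ is within $\rho_i/q$ of $T$. So on $T_{i+1}\cap(Z_s+\fu(2\rho_i))$ we have $|p|\ll(H^{-1/4}+q^{-1})\|p_s\|_{\rho_i}$, with a constant depending only on $\fu$. For $q$ and $m$ large, this gives $|p|\le q^{-1/2}\|p_s\|_{\rho_i}$ there. Now apply the goodness of $\rho_i$ at each $u_{Z_s}y$ and sum over $s$. This proves \eqref{step}.

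Hence $\mu_y(T)\le16^{1-J}\mu_y(\fu(2R))$. There are at most $2^{J_0}$ choices of the scales, so the total is at most $16\cdot2^{-J_0}\mu_y(\fu(2R))$. Since $J_0\ge\frac14\log_qH-1$, the lemma follows.
\end{proof}

\subsection{Returns near the centralizer}
Let $C$ be the centralizer of $\fu$ in $G$, and let $\cO=\{g\in G:\|g\|<2,\ \|g^{-1}\|<2\}$. As $r\ge3$, there is an index $l\notin\{j,k\}$. Let $a_0\in A$ act on $V_l$ by a scalar greater than one and on $V_l^\perp$ by a scalar. Then $a_0$ commutes with $U$. Let $b_t\in A$ act by $e^{(n-1)t}$ on $V_1$ and by $e^{-t}$ on $V_1^\perp$.

\begin{lemma}\label{exact}
For almost every $y$, only finitely many $i\ge0$ satisfy $a_0^iy\in(\cO\cap C)y$.
\end{lemma}

\begin{proof}
Let $\cA_y$ be the algebra of $y$-rational endomorphisms commuting with $\fu$. We first show that it is almost surely a field. For non-degenerate $\fu$ this is Lemma \ref{algebra}(a). For degenerate $\fu$, let $W_y$ be the smallest $y$-rational subspace containing $v$, so that $W_{b_ty}=b_tW_y$. For $0<d<n$, the exponents of $b_t$ on $\bigwedge^dV$ are $n-d$ and $-d$. So if $W_y\ne V$, the covolume of $W_{b_ty}$ tends to infinity in one direction of time. By recurrence, $W_y=V$ almost surely. Then the eigenvalue at $v$ embeds $\cA_y$ in $\RR$, so $\cA_y$ is a field.

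Thus $V$ is a free module over $\cA_y\otimes\RR$, of rank $e$ dividing $n$. We have $e>1$, since otherwise $\cA_y\otimes\RR$ would be its own centralizer and would contain the nilpotent elements of $\fu$. As $n$ is odd, $e\ge3$. So every nonzero element of $\cA_y\otimes\RR$ has rank at least $3$ on $V$.

Suppose that $a_0^iy=c_iy$ with $c_i\in\cO\cap C$ for infinitely many $i$. Then $c_i^{-1}a_0^i\in\cA_y$. A limit point of $c_i^{-1}a_0^i/\|a_0^i\|$ is an element of $\cA_y\otimes\RR$ of rank $d_l\in\{1,2\}$, a contradiction.
\end{proof}

For $g\in G$ and $Z,Z'\in\fu$, put $g(Z)=u_Zgu_Z^{-1}$. Then
\begin{equation}\label{shear}
 g(Z)=g+[Z,g]-ZgZ,\qquad [Z',g(Z)]=[Z',g]-Z'gZ-ZgZ'.
\end{equation}
Define
\[
 |g|_m=\sup_{Z\in\fu(2^m)}\bigl(\|[Z,g]\|+\|ZgZ\|\bigr)\ \asymp\sup_{Z\in\fu(2^m)}\|g(Z)-g\|.
\]
Since $ZgZ=[Z,g]Z$, for $m\ge0$ we have
\begin{equation}\label{depth}
 2|g|_m\le|g|_{m+1}\le4|g|_m,\qquad 2^m\|[g,\fu]\|\le|g|_m\le2\cdot4^m\|[g,\fu]\|.
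\end{equation}
Let $\Delta(y,y')$ be the minimum of $\|[g,\fu]\|$ over the finitely many $g\in\cO$ with $gy=y'$, or $\infty$ if there is no such $g$. Let $\nu_y$ be the ergodic component of $\mu$ at $y$ with respect to $a_0$.

\begin{proposition}\label{dimension}
There is $\delta_1>0$ such that for almost every $y\in\Omega$ and all sufficiently large $m$, depending on $y$,
\[
 \nu_y\{y':\Delta(y,y')<2^{-m}\}\le2^{-\delta_1m}.
\]
\end{proposition}

\begin{proof}
Let $a$ be a power of $a_0$. Let $B_m$ be the set of $y\in\Omega$ such that $ay=gy$ for some $g\in\cO$ with $1/4<|g|_m\le1$. We first show that, for some $\delta_2>0$,
\begin{equation}\label{Bm}
 \mu(B_m)\ll2^{-\delta_2m}\qquad\text{uniformly in }a .
\end{equation}
Apply Proposition \ref{count} with $\theta=\delta_0/2$, and let $m$ be large. Fix $\epsilon\in\Theta$, and put $H=2^{\epsilon m}$ and $R=2^mH$. Let $B\subset B_m$ be the set of points at which the conclusion of that proposition holds with this $\epsilon$. The finitely many sets $B$ cover $B_m$.

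Fix $y\in B$. For each $Z\in\fu(R)$ with $u_Zy\in B$, including $Z=0$, choose $g_Z\in\cO$ with $au_Zy=g_Zu_Zy$ and $1/4<|g_Z|_m\le1$. Since $a$ commutes with $u_Z$,
\[
 \gamma_Z=g_0^{-1}\,g_Z(-Z)\in\Gamma_y .
\]
We check that $\gamma_Z$ satisfies \eqref{gamma}. By \eqref{shear} and polarization, $\|\gamma_Z\|\ll H^2$ and $\|[\gamma_Z,\fu]\|\ll2^{-m}H^2$. If $\fu$ is degenerate, write $Z=s\,v\otimes\ell$ with $|s|<R$. For a unit vector $z\in\ker\ell$,
\[
 \gamma_Zz=g_0^{-1}g_Zz-s\,\ell(g_Zz)\,g_0^{-1}v .
\]
Here $|\ell(g_Zz)|\le2^{-m}$, $|\ell(g_Zv)|\le4^{-m}$, and $\dist(g_0^{-1}v,\RR v)\ll2^{-m}$. So $|\gamma_Z|_\fu\ll1$. It follows that $\gamma_Z$ takes at most $H^\theta$ values.

Fix one value $\gamma$ and put $g=g_0\gamma$. Whenever $\gamma_Z=\gamma$, we have $g(Z)=g_Z$, so $\|g(Z)\|\le2$. Let $Z_1$ be one such $Z$. Then $g(Z_1+Z')=g_{Z_1}(Z')$, and $|g_{Z_1}|_m>1/4$ shows that this has norm $\gg H$ for some $Z'\in\fu(R)$. So some matrix entry $p$ of $g(\cdot)$ has $\|p\|_R\gg\|p\|_{2R}\gg H$. All $Z$ with $\gamma_Z=\gamma$ then satisfy $|p(Z)|\le2\le H^{-3/4}\|p\|_R$. By Lemma \ref{decay}, summing over $\gamma$,
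\[
 \mu_y\{Z\in\fu(R):u_Zy\in B\}\ll H^{\theta-\delta_0}\mu_y(\fu(2R))\qquad\text{for all }y\in B.
\]
Lemma \ref{transport}(a) gives $\mu(B)\ll H^{-\delta_0/2}$, which proves \eqref{Bm}.

If $y\in\Omega$ and $0<\Delta(y,ay)<\rho$ with $\rho$ small, then by \eqref{depth} we have $y\in B_m$ for some $m\ge\frac12\log_2(1/\rho)-2$. Thus
\[
 \mu\{y\in\Omega:\ 0<\Delta(y,a_0^iy)<\rho\}\ll\rho^{\delta_2/2}\qquad\text{uniformly in }i.
\]
For almost every $y$, the sequence $(a_0^iy)_{i\ge0}$ is equidistributed for $\nu_y$. By Lemma \ref{exact}, only finitely many of its terms have $\Delta(y,a_0^iy)=0$. The set $\{y':\Delta(y,y')<\rho\}$ is open, so Fatou's lemma gives
\[
 \int_\Omega\nu_y\{y':\Delta(y,y')<\rho\}\,d\mu(y)\ll\rho^{\delta_2/2}.
\]
The proposition, with $\delta_1=\delta_2/4$, follows from Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\subsection{Shearing}

\begin{proposition}\label{orbit}
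For every small $\zeta>0$ there are $y\in Y$ and a unipotent $c\in G$ with $0<\|c-1\|\ll\zeta$ such that $c^iy\in Y$ for all $i\ge0$.
\end{proposition}

\begin{proof}
For $y\in X'$, consider the closed set
\[
 S_y=\{s\in C:\ su_Zy\in Y\text{ for all }Z\in F_y\}.
\]
It contains $1$. By (L1), $S_{u_Zy}=S_y$ whenever $Z\in\fu$ and $y,u_Zy\in X'$. Give the spaces of closed subsets of $\fu$ and of $C$ the Chabauty topology. On a compact set where $y\mapsto F_y$ is continuous, the map $y\mapsto S_y$ is upper semicontinuous, hence Borel. Applying Lusin's theorem twice, we find a compact set $L\subset X'$ on which both maps are continuous. We require $\mu(L)>3/4$; a further lower bound on $\mu(L)$ is imposed in Step 2.

\smallskip
\emph{Step 1: pairs which separate at a prescribed scale.}
Let $\eta$ be much smaller than $\zeta$. Partition $Y$ into finitely many small Borel sets $Q$, and write the points of $Q$ uniquely as $hy_Q$, with $y_Q$ fixed and $h$ close to $1$. For $y=hy_Q$ and $y'=h'y_Q$ put $g=h'h^{-1}$; we may assume that always $\|g-1\|<\eta$. Using a right invariant Riemannian metric on $G$, define
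\[
 \varrho_m(y,y')=\sup_{Z\in\fu(2^m)}\dist(u_Zh,u_Zh')=\sup_{Z\in\fu(2^m)}\dist(g(Z),1).
\]
These are metrics on $Q$, increasing with $m$.

A subset of a $\varrho_m$-ball of radius $2\zeta$ which is $\zeta/2$-separated for $\varrho_{m+1}$ has at most $M$ elements, where $M$ does not depend on $m$, $\zeta$ or $\eta$. Indeed, take the elements $g$ relative to the centre of the ball. The quadratic maps $Z\mapsto g(2^mZ)-1$ then have coefficients $O(\zeta)$, and their coefficient vectors are $\gg\zeta$ apart.

Put $\beta_m(y)=\nu_y\{y'\in L\cap Q:\varrho_m(y,y')\le\zeta\}$, where $y\in Q$. It is positive for almost every $y\in L$. We claim that
\begin{equation}\label{ratio}
 \int_L\frac{\beta_m}{\beta_{m+1}}\,d\mu\le M .
\end{equation}
To see this, let $\sigma$ be the restriction of one ergodic component to $L\cap Q$. Take a maximal $\zeta/2$-separated set $\{y_i\}\subset Q$ for $\varrho_{m+1}$, and split $Q$ into cells $Q_i$ lying within $\zeta/2$ of $y_i$. On $Q_i$ we have $\beta_{m+1}\ge\sigma(Q_i)$, while $\beta_m$ is at most the $\sigma$-measure of the $\varrho_m$-ball of radius $2\zeta$ about $y_i$. Each point lies in at most $M$ of these balls. So $\int\beta_m/\beta_{m+1}\,d\sigma\le M\sigma(Q)$, and \eqref{ratio} follows.

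By \eqref{depth}, $\varrho_m(y,y')\le\zeta$ implies $\Delta(y,y')<2^{-m}$. Proposition \ref{dimension} and Fatou's lemma therefore give
\[
 \liminf_{N\to\infty}\frac1N\sum_{m=0}^{N-1}\int_L\log_2\frac{\beta_m}{\beta_{m+1}}\,d\mu\ \ge\ \delta_1\,\mu(L\cap\Omega)\ \ge\ \frac{\delta_1}4 .
\]
For $t\ge1$ we have $(\log_2t)^2\le2t$. By \eqref{ratio} and the Cauchy--Schwarz inequality, there are arbitrarily large $m$ with
\[
 \mu\{y\in L:\ \beta_m(y)>\beta_{m+1}(y)\}\ \ge\ p_0:=\frac{\delta_1^2}{50M}.
\]
The number $p_0$ does not depend on $L$ or $\eta$. By (L2), $F_y$ is $a_0$-invariant, so it is almost surely constant on ergodic components. Thus almost every $y$ in the last set has a partner $y'\in L$ with $F_{y'}=F_y$ and $\varrho_m(y,y')\le\zeta<\varrho_{m+1}(y,y')$. In other words,
\begin{equation}\label{partner}
 y'=gy\in L,\qquad F_{y'}=F_y,\qquad\|g-1\|<\eta,\qquad|g|_m\asymp\zeta .
\end{equation}

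\smallskip
\emph{Step 2: moving the pair.}
Choose $\xi>0$ such that $\omega_y(\xi,2^m)\le1/3$ outside a set of measure less than $p_0/3$. Choose $\mu(L)$ so close to one that, by Lemma \ref{transport}(b),
\[
 \mu_y\{Z\in\fu(2^m):u_Zy\notin L\}<\tfrac13\,\mu_y(\fu(2^m))
\]
outside a set of measure less than $p_0/3$. Neither choice depends on $m$ or $\eta$.

Some $y\in L$ has both these properties and a partner as in \eqref{partner}. Some matrix entry $p$ of $g(\cdot)-g$ has $\|p\|_{2^m}\gg\zeta$. So there is $Z\in\fu(2^m)$ with $u_Zy\in L$ and $|p(Z)|\gg\xi\zeta$. By \eqref{shear},
\[
 \xi\zeta\ll\|g(Z)-g\|\ll\zeta,\qquad\|[g(Z),\fu]\|\ll2^{-m}.
\]

\smallskip
\emph{Step 3: the limit.}
Let $\eta\to0$ and $m\to\infty$. We obtain points $y_i$, $y_i'=g_iy_i$ and $z_i=u_{Z_i}y_i$ of $L$, with $g_i\to1$. Along a subsequence, $y_i$ and $y_i'$ tend to some $y\in L$, the $z_i$ tend to some $z\in L$, and $c_i=g_i(Z_i)$ tends to some $c\in C$ with $0<\|c-1\|\ll\zeta$. Since $c_i$ is conjugate to $g_i$, the element $c$ is unipotent. From $S_{z_i}=S_{y_i}$ we get $S_z=S_y$.

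Let $s\in S_y$ and $Z\in F_z$. By continuity on $L$, there are $s_i\in S_{y_i'}$ and $Z_i'\in F_{z_i}$ with $s_i\to s$ and $Z_i'\to Z$. Now $Z_i'+Z_i\in F_{y_i}=F_{y'_i}$, so
\[
 s_iu_{Z_i'}c_iz_i=s_iu_{Z_i'+Z_i}\,y_i'\in Y .
\]
In the limit, $scu_Zz=su_Zcz\in Y$. Thus $sc\in S_z=S_y$. Starting from $s=1$, we find $c^i\in S_y$ for all $i\ge0$. As $0\in F_y$, this gives $c^iy\in Y$.
\end{proof}

\subsection{Unipotent orbits}
Write $c=\exp(\tau N)$ with $N$ nilpotent and $\|N\|=1$, and replace $y$ by $c^iy$ with $i\ge\tau^{-2}$. Letting $\zeta\to0$ and passing to a limit, we find a full orbit of a non-trivial unipotent one-parameter group in $Y$. So the next lemma completes the proof of Theorem \ref{zero}.

\begin{lemma}
If $N\ne0$ is nilpotent, then $Y$ contains no orbit of $\exp(\RR N)$.
\end{lemma}

\begin{proof}
Suppose that $\exp(\RR N)y\subset Y$. Let $e_1^*$ be the first coordinate. The eigenspaces of $\Ad(b_t)$ with nonzero exponent consist of the matrices $w\otimes e_1^*$ with $e_1^*(w)=0$, and of their transposes.

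First let $N=w\otimes e_1^*$. By Minkowski's theorem, $y$ has nonzero vectors $z$ arbitrarily close to the line $\RR w$. Admissibility in the dual space gives $e_1^*(z)\ne0$. So $\exp(sN)z=z+se_1^*(z)w$ can be made arbitrarily short, contradicting the compactness of $Y$. The transposed case follows by duality.

Next let $N$ have a nonzero component in one of these two eigenspaces. As $t\to+\infty$ or $t\to-\infty$, the line $\RR\Ad(b_t)N$ tends to the line through this component. A limit point of $b_ty$ brings us back to the first case.

Finally let $N$ commute with $b_t$. Then $Y$ carries a probability measure invariant under both flows. Let $\sigma_x$ be its ergodic components for $\exp(\RR N)$, and let $H_x<G$ be the stabilizer of $\sigma_x$. By Ratner's theorem \cite{R2}, $\supp\sigma_x$ is a single closed $H_x$-orbit. We have $H_{b_tx}=b_tH_xb_t^{-1}$, so by recurrence the Lie algebra of $H_x$ is almost surely $\Ad(b_t)$-invariant. By the first case, it contains no eigenvector with nonzero exponent. So the identity component $H_x^\circ$ commutes with $b_t$ and preserves $V_1$.

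Take a point $y'\in\supp\sigma_x$ recurrent for $\exp(\RR N)$. Then $\exp(s_iN)y'=h_iy'$, with $s_i\to\infty$ and $h_i\to1$ in $H_x^\circ$. The elements $\gamma_i=h_i^{-1}\exp(s_iN)$ lie in $\Gamma_{y'}$ and preserve $V_1$. By Lemma \ref{algebra}(a) they generate a field $F$. But $\gamma_i/\|\gamma_i\|$ tends to a nonzero multiple of a positive power of $N$. This is a nonzero nilpotent element of $F\otimes\RR$, which is impossible.
\end{proof}

\section{Conclusion}\label{conclusion}

\subsection{Completing the proof of Theorem \ref{main}}
It suffices to treat one signature. Let $Y=Y_\delta$, and choose $a\in A$ acting on the $V_j$ by distinct scalars.

The restriction of $a$ to $Y$ has zero topological entropy. This follows from Theorem \ref{zero} by the averaging argument of \cite{EKL} and \cite[proof of Prop.~4.1]{EK}, which we recall. If the topological entropy were positive, the variational principle would give an $a$-invariant measure on $Y$ of positive entropy. Its averages over large boxes in $A$ have the same entropy. Entropy is upper semicontinuous on the $a$-invariant probability measures on $Y$ (see \cite{EKL}), so a limit of these averages is $A$-invariant and has positive entropy. One of its $A$-ergodic components then contradicts Theorem \ref{zero}.

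Fix a small $\eta'>0$. Suppose that $y,y'\in Y$ and $\dist(a^ty,a^ty')<\eta'$ for all integers $|t|\le T$. Since the injectivity radius is bounded below on $Y$, we have $y'=gy$ with $\|a^tga^{-t}-1\|\ll\eta'$ for all these $t$. Therefore $\|g-g^0\|\ll e^{-cT}$, where $c>0$ depends only on $a$.

Take for $T$ a sufficiently large constant multiple of $\log D$. By Proposition \ref{separation}, the members of the family $a^{-T}\cP(D)$ are then pairwise $(2T+1,\eta')$-separated for $a$. As the topological entropy vanishes,
\[
 \#\cP(D)\le e^{o(T)}=D^{o(1)}.
\]
Together with \eqref{size}, this proves the theorem. \qed

\subsection{Even degrees and Proposition \ref{even}}\label{evendeg}
Let $n=2s$ and fix a totally real field $F$ of degree $s$. Let $p$ be a large prime and let $q<2p$ be the next prime; both are unramified in $F$. The fields $K=F(\sqrt{-pq})$ are pairwise non-isomorphic, and $D_K\ll p^{n}$.

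Let $\fa=(p,\sqrt{-pq})\subset\cO_K$. Then $\fa^2=(p)$ and $N\fa=p^s$. Since $pq$ generates a squarefree ideal of $F$, every $z\in\cO_K$ satisfies $2z=\alpha+\beta\sqrt{-pq}$ with $\alpha,\beta\in\cO_F$. If $z\in\fa$, then $\alpha\in\fa$, so $p\mid\alpha^2$, and $\alpha=p\alpha'$ with $\alpha'\in\cO_F$. For $z\ne0$, one of $\alpha',\beta$ is a nonzero algebraic integer, so
\[
 N_{K/\QQ}(2z)=\prod_{\sigma:F\to\RR}\bigl(p^2\sigma(\alpha')^2+pq\,\sigma(\beta)^2\bigr)\ge p^{2s}.
\]
The class $\fc$ of $\fa^{-1}$ therefore has $m(\fc)\ge2^{-n}p^s\gg\sqrt{D_K}$. Counting the primes $p\ll D^{1/n}$ proves the proposition. \qed

\subsection{Remaining questions}
Our argument does not make the constant in Theorem \ref{main} effective. It also does not decide whether, for fixed $\delta$, the number of exceptional fields is finite; for totally real fields that is the conjecture of \cite{ELMV}. Complex cubic fields are outside its reach, because $A$ then has rank one. The examples of \S\ref{evendeg} are CM fields, and one may ask whether the estimate of Theorem \ref{main} holds in even degree for fields of unit rank at least two which have no subfield of index two.

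\end{document}
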